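\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diver}{div}

\theoremstyle{plain}
\newtheorem*{mta}{Theorem A}
\newtheorem*{mtb}{Theorem B}
\newtheorem*{mtc}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
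\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Bilinear control and minimal time for the many-body Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ interacting quantum particles in $\R^d$ or on a torus, driven by finitely many external potentials whose amplitudes are the controls. The potentials act on each particle separately and do not distinguish identical particles. We show that the propagator can be steered close to every unitary operator commuting with the permutations of identical particles if and only if the pair interaction is not constant. This can be done in arbitrarily small time if and only if the interaction is unbounded. In particular, atoms and molecules in $\R^3$ with Coulomb forces, whose nuclei are either fixed or quantum particles with distinct charge-to-mass ratios, are approximately controllable in any time by eight standing waves. The proof starts from the small-time limit and the saturation argument of Duca and Nersesyan. We use them to produce all one-body unitary operators instantaneously, and then to extract a two-body operation from the interaction.

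\medskip
\noindent
{\bf AMS subject classifications:} 35Q41, 81Q93, 81V70, 93B05

\medskip
\noindent
{\bf Keywords:} Many-body Schr\"odinger equation, Coulomb interaction, approximate controllability, geometric control theory, minimal time
\end{abstract}

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}\label{S:0}

This paper is concerned with the controllability of the Schr\"odinger equation for $N\ge2$ particles moving in $M=\R^d$ or $M=\T^d=\R^d/2\pi\Z^d$:
\begin{gather}
i\partial_t\psi=H\psi+\sum_{j=1}^N Z_{a_j}\lag u(t),Q(x_j)\rag\psi,\label{0.1}\\
H=\sum_{j=1}^N\Big(-\frac{\Delta_{x_j}}{2m_{a_j}}+V_{a_j}(x_j)\Big)+\sum_{i<j}Z_{a_i}Z_{a_j}w(x_i-x_j).\label{0.2}
\end{gather}
The particles are divided into $s\ge1$ non-empty species, and $a_j\in\{1,\ldots,s\}$ is the species of the $j$-th one. Species $a$ has mass $m_a>0$ and charge $Z_a\ne0$. The field $Q:M\to\R^q$ is given, and the control $u$ is a piecewise constant $\R^q$-valued function of time. The following conditions are in force throughout.

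\begin{description}
\item[(H$_1$)] The functions $V_1,\ldots,V_s,w$ are real, and $w$ is even. If $v$ is any one of them, then for each $\eta>0$ there is $C_\eta$ such that
$$
\int_M|v||f|^2\dd x\le\eta\|\nabla f\|^2+C_\eta\|f\|^2,\qquad f\in H^1(M).
$$
\item[(H$_2$)] The ratios $|Z_a|/m_a$ are pairwise distinct. The components of $Q$ are bounded, and their span contains $\cos\lag k,x\rag$ and $\sin\lag k,x\rag$ for $k$ in a finite set $\cK$. This set generates the group $\Z^d$ if $M=\T^d$, and a dense subgroup of $\R^d$ if $M=\R^d$. Some $k_*\in\cK$ satisfies $\lag k_*,k\rag\neq0$ for all $k\in\cK$.
\end{description}
Condition (H$_1$) admits Coulomb singularities in any dimension $d\ge2$. If $e_l$ are the coordinate vectors, one can take $\cK=\{e_1,\ldots,e_{d-1},(1,\ldots,1)\}$ on $\T^d$, and
$$
\cK=\{e_1,\,e_2,\,e_3,\,(\sqrt2,\sqrt3,\sqrt5)\}
$$
on $\R^3$. The latter choice corresponds to $q=8$ controls.

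By the KLMN theorem \cite[Theorem X.17]{RS}, $H$ is a self-adjoint operator in $\cH=L^2(M^N)$ with form domain $H^1(M^N)$. We write $\cR_T(u)$ for the propagator of \eqref{0.1} from time $0$ to time $T$. Let $\fS$ be the group of permutations of the particles that preserve the species, and let $\cG$ be the group of unitary operators in $\cH$ commuting with $\fS$. Then $\cR_T(u)\in\cG$ for every control. Our purpose is to decide when this is the only constraint, and how much time the control takes.

Spin and statistics are described by a unitary representation of $\fS$ in a finite-dimensional space $\mathbb S$: one permutes the spin variables and multiplies by the signature for each fermionic species. A {\it state} is a unit vector $\Psi\in\cH\otimes\mathbb S$ fixed by $\fS$. Its {\it spin density matrix} is the partial trace of $|\Psi\rag\lag\Psi|$ over $\cH$. This matrix is conserved, since \eqref{0.1} does not involve the spins. For spinless bosons or fermions, it is the number $1$.

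\begin{mta}
Assume that $w\notin L^\infty(M)$, as is the case for $M=\R^3$ and $w(x)=1/|x|$. Let $\Psi_0$ and $\Psi_1$ be states with the same spin density matrix. Then for any $T>0$ and $\e>0$ there is a control $u$ such that
$$
\|(\cR_T(u)\otimes1)\Psi_0-\Psi_1\|<\e.
$$
\end{mta}

The states need not be bound states, and nothing is assumed about the spectrum of $H$. Theorem A is a consequence of the following result on propagators. We set
$$
\osc w=\operatorname{ess\,sup}w-\operatorname{ess\,inf}w\in[0,+\infty].
$$

\begin{mtb}
For any $U\in\cG$, $\psi_1,\ldots,\psi_n\in\cH$, and $\e>0$, there is a constant $C>0$, independent of $w$, $V_a$, $m_a$, and $Q$, with the following property. If $\osc w>0$ and $T>C/\osc w$, then there is a control $u$ such that
$$
\|\cR_T(u)\psi_k-U\psi_k\|<\e,\qquad k=1,\ldots,n.
$$
\end{mtb}

The dependence on $w$ is optimal. Let us call {\it one-body unitary} an operator of the form $U_{a_1}\otimes\cdots\otimes U_{a_N}$, where $U_1,\ldots,U_s$ are unitary in $L^2(M)$, and put $\zeta=\sum_{i<j}|Z_{a_i}Z_{a_j}|$.

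\begin{mtc}
Assume that $w\in L^\infty(M)$. For any $T>0$ and any control $u$, the operator $\cR_T(u)$ is within distance $\frac12\zeta T\osc w$, in operator norm, of a one-body unitary. Moreover, there are $U\in\cG$ and a unit vector $\psi\in\cH$, independent of $w$, such that $\|\cR_T(u)\psi-U\psi\|<1/4$ implies $\zeta T\osc w>1$.
\end{mtc}

Thus the propagators are dense in $\cG$ exactly when $w$ is not constant, and those at any prescribed time $T>0$ are dense exactly when $w$ is unbounded. All approximations are in $L^2$. The proof gives no bound for the size of the controls and no explicit value of $C$.

Whether a molecule can be driven to an arbitrary state by external fields is one of the original questions of quantum control; see Ramakrishna et al.~\cite{RSDRP} and Le Bris~\cite{LB}. It has mostly been studied for finite-dimensional models. For these, a well-known principle says that one entangling Hamiltonian and fast local operations are universal (Dodd et al.~\cite{DNBT}), and that the interaction sets the time scale (Khaneja et al.~\cite{KBG}). Identical particles with finitely many modes are treated by Oszmaniec and Zimbor\'as~\cite{OZ}, and permutation-invariant spin systems by Albertini and D'Alessandro~\cite{AD} and Kazi et al.~\cite{KLC}.

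For the Schr\"odinger equation itself, the large-time results of Chambrion et al.~\cite{CMSB}, Boscain et al.~\cite{BCCS}, and Nersesyan~\cite{N10} require a discrete spectrum and non-resonance conditions, while Mirrahimi~\cite{Mir} deals with bound states. Morancey and Nersesyan~\cite{MN} control finitely many non-interacting particles on an interval. Small-time control of the phase was discovered by Duca and Nersesyan~\cite{DN}, who adapted the method of Agrachev and Sarychev~\cite{AS} to bilinear systems. It was extended to $\R^d$ by Duca and Pozzoli~\cite{DP}. Building on it, Beauchard and Pozzoli~\cite{BP1} proved small-time approximate controllability of one particle on $\T^d$ and $\R^d$. This is the result closest to ours. Later work covers magnetic drifts~\cite{Poz} and nonlinear equations~\cite{N26a,N26b}. In the many-body setting, Lauritsen et al.~\cite{LLO} construct, for short times, a space-analytic potential that reproduces a given one-particle density. They do not prescribe the wave function.

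To our knowledge, Theorems A and B are the first global controllability results for interacting identical particles in the continuum, even in large time. They cannot be obtained by regarding \eqref{0.1} as one particle in $M^N$ and applying \cite{BP1}. That argument needs arbitrary phases on the configuration space, whereas saturation of one-body fields gives only one-body phases. Indeed, Theorem C shows that the conclusion of \cite{BP1} fails here for bounded $w$.

Let us outline the proof. For $\theta=(\theta_1,\ldots,\theta_s):M\to\R^s$, we write
\begin{equation}\label{0.3}
\widehat\theta(x)=\sum_{j=1}^N\theta_{a_j}(x_j),\qquad \B(\theta)_a=\frac{|\nabla\theta_a|^2}{2m_a}.
\end{equation}
The starting point is the following many-body form of the limit of \cite{DN}:
\begin{equation}\label{0.4}
e^{-i\de^{-1/2}\widehat\theta}\,e^{-i\de tH}\,e^{i\de^{-1/2}\widehat\theta}\to e^{-it\widehat{\B(\theta)}}\quad\text{as }\de\to0^+.
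\end{equation}
Each application of $\B$ brings in another power of the charge-to-mass ratio. Hence saturation separates the species and gives an arbitrary phase for each of them. Next, as in \cite{BP1}, we obtain gradient flows. One of these flows contracts the space to a point, and conjugation by it accelerates the kinetic energy but not the potentials. (Dilations are used to contract time on $\R^d$ in \cite{BP2}.) This yields all one-body unitaries in zero time.

The interaction enters at the second stage. A large one-body penalty confines the particles to finitely many orbitals of our choice. We gather the orbitals into two clouds and interlace their supports. The interaction then reduces to a quadratic function of the charge of one cloud, with a coupling constant comparable to $\osc w$. A second saturation argument, by induction on the number of bodies, shows that these operations generate $\cG$.

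Section~\ref{S:1} introduces the reachable set and states two limits, which are proved in Section~\ref{S:3}. Theorems A and B are derived in Section~\ref{S:2}. The two saturation arguments are given in Section~\ref{S:4}, and Theorem C is proved in Section~\ref{S:5}.

\subsubsection*{Notation}

$\|\cdot\|$ is the $L^2$ norm. Scalar products $\lag\cdot,\cdot\rag$ are linear in the first argument. Groups of unitary operators carry the strong topology, and closures are taken within the unitary group.

\smallskip\noindent
$x^l$ is the $l$-th coordinate of $x\in M$.

\smallskip\noindent
$H_0$ is the kinetic part of \eqref{0.2}, $\cV=H-H_0$ is the total potential, and $W$ is the last sum in \eqref{0.2}.

\smallskip\noindent
$\fM$ is the algebra of $s$-tuples $A=(A_1,\ldots,A_s)$ of bounded operators in $L^2(M)$, with componentwise operations. Vectors of $\R^s$, such as $Z=(Z_a)$ and $m=(m_a)$, are multiplied componentwise and are regarded as elements of $\fM$.

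\smallskip\noindent
For $A\in\fM$, the operator $A^{(j)}$ is $A_{a_j}$ acting on the variable $x_j$, and
$$
\Gamma(A)=A^{(1)}\cdots A^{(N)},\qquad \widehat A=A^{(1)}+\cdots+A^{(N)}.
$$
Thus $\Gamma(e^{iA})=e^{i\widehat A}$, and the one-body unitaries are the $\Gamma(U)$ with $U\in\fM$ unitary.

\smallskip\noindent
For $X_1,\ldots,X_k\in\fM$, we define the symmetric multilinear expression
$$
S_k(X_1,\ldots,X_k)=\sum_{j_1,\ldots,j_k\text{ distinct}}X_1^{(j_1)}\cdots X_k^{(j_k)}.
$$
For an orthogonal projection $P\in\fM$, we set $S_P=S_2(ZP,ZP)$.

\section{Preliminaries}\label{S:1}

Let $\cA$ be the closure in $\R_+\times\cG$ of the set of all pairs $(T,\cR_T(u))$, and let $\cA_0=\{U:(0,U)\in\cA\}$. Concatenating controls, we see that
\begin{equation}\label{1.1}
(T,U),\,(T',U')\in\cA\quad\Longrightarrow\quad(T+T',UU')\in\cA.
\end{equation}
In particular, $\cA_0$ is a closed semigroup, similar to the one used in \cite{BP1}. Suppose that $B$ is a bounded self-adjoint operator with $e^{-itB}\in\cA_0$ for all $t\ge0$. Then \eqref{1.1} and the Trotter product formula give
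\begin{equation}\label{1.2}
(t,e^{-it(H+B)})\in\cA,\qquad t\ge0.
\end{equation}

Let $G$ be a closed semigroup of unitary operators in a separable Hilbert space. We denote by $\fg(G)$ the set of operators $B_1+iB_2$, where $B_1,B_2$ are bounded, self-adjoint, and satisfy $e^{-itB_1},e^{-itB_2}\in G$ for all $t\in\R$.

\begin{proposition}\label{P:1.1}
The set $\fg(G)$ is a complex Lie algebra. It contains the limit of any weakly convergent sequence of its elements.
\end{proposition}

\begin{proof}
For bounded self-adjoint $A$ and $B$, we have
\begin{align*}
e^{-i(A+B)}&=\lim_{n\to\infty}\big(e^{-iA/n}e^{-iB/n}\big)^n,\\
e^{-[A,B]}&=\lim_{n\to\infty}\big(e^{-iA/n}e^{-iB/n}e^{iA/n}e^{iB/n}\big)^{n^2},
\end{align*}
which proves the first assertion. For the second, we may pass to real and imaginary parts and assume that the operators are self-adjoint. The sequence is bounded. By separability and Mazur's lemma, some convex combinations of its terms converge strongly to the same limit. Their exponentials then converge strongly as well.
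\end{proof}

The next proposition says that the singular potential $\cV$ can be ignored in all the small-time limits that we need.

\begin{proposition}\label{P:1.2}
Let $A$ be essentially self-adjoint on a dense subspace $\cD\subset H^2(M^N)$ of $\cH$. For $\de\in(0,1]$, let $g_\de$ be a unitary operator mapping $\cD$ into $H^2(M^N)$, and let $\Theta_\de$ be a bounded real function on $M^N$. Suppose that
\begin{equation}\label{1.3}
g_\de^*(\de H_0+\Theta_\de)g_\de\chi\to A\chi\quad\text{as $\de\to0^+$, for all }\chi\in\cD,
\end{equation}
and that one of the following conditions holds:
\begin{itemize}
\item[(a)] $\Theta_\de=0$;
\item[(b)] $g_\de$ is a multiplication operator, and $\de\|\Theta_\de\|_{L^\infty}$ is bounded.
\end{itemize}
Then $g_\de^*e^{-it(\de H+\Theta_\de)}g_\de\to e^{-itA}$ strongly for any $t\in\R$.
\end{proposition}

Let us record two special cases, with $\cD=C_c^\infty(M^N)$. Suppose that $\theta:M\to\R^s$ is smooth with bounded gradient. Put $v_a=\nabla\theta_a/m_a$ and
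$$
L_\theta=-i\sum_{j=1}^N\Big(v_{a_j}(x_j)\cdot\nabla_{x_j}+\frac12\diver v_{a_j}(x_j)\Big).
$$
The fields $v_a$ are complete, and the unitary push-forward by their flows preserves $\cD$. By \cite[Theorem VIII.10]{RS}, $L_\theta$ is essentially self-adjoint on $\cD$, and $e^{-itL_\theta}$ is this push-forward. For $\la\in\R$, we have
$$
e^{-i\la\widehat\theta}H_0e^{i\la\widehat\theta}=H_0+\la L_\theta+\la^2\widehat{\B(\theta)}\quad\text{on }\cD.
$$
With $\la=\de^{-1/2}$, case (a) gives the limit \eqref{0.4}. With $\la=\de^{-1}$, case (b) gives
\begin{equation}\label{1.4}
e^{-i\de^{-1}\widehat\theta}\,e^{-i\de t(H-\de^{-2}\widehat{\B(\theta)})}\,e^{i\de^{-1}\widehat\theta}\to e^{-itL_\theta}\quad\text{as }\de\to0^+.
\end{equation}
For one particle, \eqref{1.4} is due to Beauchard and Pozzoli~\cite{BP1}.

The last proposition is a form of the quantum Zeno effect~\cite{FP}; it is also related to the monotone convergence theorem for forms~\cite{Sim}. Let $E_1,\ldots,E_s$ be finite-dimensional subspaces of $H^1(M)$, and let $\cE=E_{a_1}\otimes\cdots\otimes E_{a_N}$. We denote by $W_\cE$ the self-adjoint operator in $\cE$ defined by the restriction of the quadratic form of $W$.

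\begin{proposition}\label{P:1.3}
There are self-adjoint elements $B_\la\in\fM$, $\la>0$, such that
$$
e^{-it(H+\widehat B_\la)}\phi\to e^{-itW_\cE}\phi\quad\text{as }\la\to+\infty
$$
for all $\phi\in\cE$ and $t\in\R$.
\end{proposition}

Propositions~\ref{P:1.2} and~\ref{P:1.3} are proved in Section~\ref{S:3}.

\section{Approximate controllability}\label{S:2}

We rely on two saturation properties, whose proofs are postponed to Section~\ref{S:4}. The first extends the control of phases of \cite{DN} to several species. The second does not involve the equation.

\begin{proposition}\label{P:2.1}
For any measurable $\theta:M\to\R^s$, we have $e^{i\widehat\theta}\in\cA_0$.
\end{proposition}

\begin{proposition}\label{P:2.2}
Let $\sigma=1$ or $\sigma=-1$. The finite products of one-body unitaries and operators $e^{i\sigma tS_P}$, where $t\ge0$ and $P\in\fM$ is an orthogonal projection, are dense in $\cG$.
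\end{proposition}

The next two theorems realise the factors of these products.

\begin{theorem}\label{T:2.3}
Every one-body unitary belongs to $\cA_0$.
\end{theorem}

\begin{proof}
It is enough to act on one species $a$ at a time.

{\it Step 1. A change of variables.} Define an interval $I$, a diffeomorphism $y:I\to\R$, and functions $\varphi,b$ by
$$
\begin{array}{lllll}
M=\T^d:& I=(-\pi,\pi),& y=2\tan(x/2),& \varphi=\cos x,& b=1+y^2/4,\\[2pt]
M=\R^d:& I=\R,& y=\sinh x,& \varphi=-\log\cosh x,& b=\sqrt{1+y^2}.
\end{array}
$$
In both cases $\mathrm dy/\mathrm dx=b(y)$, $b(0)=1$, and the equation $\dot x=\varphi'(x)$ becomes $\dot y=-y$. We make this change in every coordinate. As $I^d$ has full measure in $M$, the formula
$$
(Jf)(y)=f(x(y))\prod_{l=1}^db(y^l)^{-1/2}
$$
defines a unitary operator $J:L^2(M)\to L^2(\R^d)$. For $U$ unitary in $L^2(\R^d)$, let $\Gamma_a(U)$ be the one-body unitary that acts as $J^*UJ$ on species $a$ and as the identity on the others. The set
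$$
G=\{U:\Gamma_a(U)\in\cA_0\}
$$
is a closed semigroup, and we must show that it is the whole unitary group. By Proposition~\ref{P:2.1}, it contains $e^{if(y)}$ for every real measurable $f$.

{\it Step 2. Dilations.} Let $\theta_a(x)=m_a\sum_l\varphi(x^l)$, and let the other components of $\theta$ vanish. By Proposition~\ref{P:2.1} and \eqref{1.2}, the left-hand side of \eqref{1.4}, paired with the time $\de t$, belongs to $\cA$ for $t\ge0$. Hence $e^{-itL_\theta}\in\cA_0$. Replacing $\theta$ by $-\theta$, we get the same for $t<0$. By Step 1,
$$
e^{-itL_\theta}=\Gamma_a(D_{e^{-t}}),\quad\text{where }(D_rf)(y)=r^{-d/2}f(y/r).
$$
Thus $D_r\in G$ for all $r>0$.

{\it Step 3. Free evolution.} On $C_c^\infty(\R^d)$, we have
$$
r\,D_r^*J\,\partial_{x^l}\,J^*D_r=b(ry^l)^{1/2}\,\partial_{y^l}\,b(ry^l)^{1/2}.
$$
Let $g_\de=\Gamma_a(D_{\sqrt\de})$ and $\cD=C_c^\infty(I^{dN})$. Since $b(0)=1$, and since the kinetic energy of the other species is simply multiplied by $\de$, the limit \eqref{1.3} holds with $\Theta_\de=0$ and
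$$
A=-\frac1{2m_a}\sum_{j:\,a_j=a}(J^*\Delta_yJ)^{(j)}.
$$
Conjugation by $J^{\otimes N}$ turns $A$ into a symmetric operator with constant coefficients on $C_c^\infty(\R^{dN})$. Therefore $A$ is essentially self-adjoint on $\cD$. By Step 2, $(\de t,g_\de^*e^{-i\de tH}g_\de)\in\cA$ for $t\ge0$. Proposition~\ref{P:1.2} now shows that $e^{-itA}\in\cA_0$. In other words, $e^{it\Delta_y}\in G$ for all $t\ge0$.

{\it Step 4. Conclusion.} The formula for the free Schr\"odinger kernel shows that $e^{-i|y|^2/2}e^{i\Delta_y/2}e^{-i|y|^2/2}$ is the Fourier transform $\mathcal F$ times a constant phase. So $G$ contains $\mathcal F$ and $\mathcal F^{-1}=\mathcal F^3$. It then contains $e^{if(p)}$ for all real measurable $f$, where $p=-i\nabla_y$. Consequently, $\fg(G)$ contains $e^{i\lag k,y\rag}$ and $e^{i\lag l,p\rag}$ for all $k,l\in\R^d$, and also
$$
\big[e^{i\lag k,y\rag},e^{i\lag l,p\rag}\big]=\big(1-e^{i\lag k,l\rag}\big)e^{i\lag k,y\rag}e^{i\lag l,p\rag}.
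$$
By Proposition~\ref{P:1.1}, the product $e^{i\lag k,y\rag}e^{i\lag l,p\rag}$ belongs to $\fg(G)$ when $\lag k,l\rag\notin2\pi\Z$, and by continuity for all $k,l$. These products span a unital $*$-algebra with trivial commutant. By the bicommutant and Kaplansky theorems, every bounded operator is a strong limit of a sequence from this algebra. Thus $\fg(G)$ contains all bounded operators. Any unitary operator equals $e^{-iB}$ with $B$ bounded and self-adjoint, so it lies in $G$.
\end{proof}

We turn to the interaction. By (H$_1$), $w$ is locally integrable. For a real function $\xi\in C_c^\infty(M)$ with $\|\xi\|=1$, define the even continuous function
$$
F_\xi(z)=\iint_{M^2}\xi(x)^2\,\xi(x')^2\,w(z+x-x')\dd x\dd x'.
$$
Let $\Lambda$ be the set of all numbers $F_\xi(z)-F_\xi(0)$, as $\xi$ and $z\in M$ vary. When $\xi^2$ runs through an approximate identity, $F_\xi\to w$ in $L^1_{\rm loc}$, so $\liminf\osc F_\xi\ge\osc w$. Since $\osc F_\xi\le2\sup_z|F_\xi(z)-F_\xi(0)|$, we obtain
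\begin{equation}\label{2.1}
\sup_{\gamma\in\Lambda}|\gamma|\ge\tfrac12\osc w.
\end{equation}

\begin{theorem}\label{T:2.4}
For any $\gamma\in\Lambda$, any orthogonal projection $P\in\fM$, and any $t\ge0$, we have $(t,e^{i\gamma tS_P})\in\cA$. In particular, $(t,1)\in\cA$.
\end{theorem}

\begin{proof}
Write $F=F_\xi$ and $\gamma=F(z)-F(0)$.

{\it Step 1. Interlaced orbitals.} For each $a$, choose an orthonormal basis $\{e_{a,\alpha}\}_{\alpha\ge1}$ of $L^2(M)$ such that $P_ae_{a,\alpha}=p_{a,\alpha}e_{a,\alpha}$ with $p_{a,\alpha}\in\{0,1\}$. Fix an integer $D$. Let $\omega_1,\ldots,\omega_D$ be smooth real $2\pi$-periodic functions with disjoint supports, each $\omega_\alpha^2$ having mean value $1$. For large integers $n$ and $\alpha\le D$, put
$$
f^n_{a,\alpha}(x)=c^n_{a,\alpha}\,\xi(x-p_{a,\alpha}z)\,\omega_\alpha(nx^1),
$$
where $c^n_{a,\alpha}>0$ normalises the function in $L^2$. For fixed $a$ and $n$, these functions have disjoint supports, all contained in a compact set independent of $n$. As $n\to\infty$, we have $c^n_{a,\alpha}\to1$, and $(f^n_{a,\alpha})^2\to\xi(\cdot-p_{a,\alpha}z)^2$ weakly-$*$ in $L^\infty(M)$. Tensor products of two such squares converge weakly-$*$ in $L^\infty(M^2)$. Since $w(x-x')$ is locally integrable on $M^2$ and $F$ is even,
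\begin{equation}\label{2.2}
\iint f^n_{a,\alpha}(x)^2f^n_{b,\beta}(x')^2w(x-x')\dd x\dd x'\to F(0)+\gamma(p_{a,\alpha}-p_{b,\beta})^2.
\end{equation}

{\it Step 2. The effective Hamiltonian.} Let $E_a$ be the span of $f^n_{a,1},\ldots,f^n_{a,D}$. For $\boldsymbol\alpha\in\{1,\ldots,D\}^N$, set
$$
f^n_{\boldsymbol\alpha}=\bigotimes_{j=1}^Nf^n_{a_j,\alpha_j},\qquad e_{\boldsymbol\alpha}=\bigotimes_{j=1}^Ne_{a_j,\alpha_j}.
$$
The functions $f^n_{\boldsymbol\alpha}$ form an orthonormal basis of $\cE$ and have disjoint supports. Hence they are eigenvectors of $W_\cE$. By \eqref{2.2}, the corresponding eigenvalue converges, as $n\to\infty$, to the eigenvalue at $e_{\boldsymbol\alpha}$ of the bounded operator
$$
H_P=\sum_{i<j}Z_{a_i}Z_{a_j}\Big(F(0)+\gamma\big(P^{(i)}-P^{(j)}\big)^2\Big).
$$

Choose a unitary $U^n\in\fM$ with $U^n_ae_{a,\alpha}=f^n_{a,\alpha}$ for $\alpha\le D$. Let $B_\la$ be given by Proposition~\ref{P:1.3}, and put
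$$
Y=\Gamma(U^n)^*e^{-it(H+\widehat B_\la)}\Gamma(U^n).
$$
Theorem~\ref{T:2.3}, \eqref{1.1}, and \eqref{1.2} imply that $(t,Y)\in\cA$. Taking first $n$ and then $\la$ large, we achieve
$$
\|Ye_{\boldsymbol\alpha}-e^{-itH_P}e_{\boldsymbol\alpha}\|<1/D\quad\text{for all }\boldsymbol\alpha\in\{1,\ldots,D\}^N.
$$
As $D\to\infty$, the vectors $e_{\boldsymbol\alpha}$ exhaust an orthonormal basis of $\cH$. Thus $(t,e^{-itH_P})\in\cA$.

{\it Step 3. Conclusion.} We have $(P^{(i)}-P^{(j)})^2=P^{(i)}+P^{(j)}-2P^{(i)}P^{(j)}$. Therefore
$$
H_P=c+\widehat{\kappa P}-\gamma S_P,\qquad\kappa_a=\gamma Z_a\Big(\sum_{j=1}^NZ_{a_j}-Z_a\Big),
$$
with a real constant $c$. The three terms commute, and the exponential of the first two is a one-body unitary. We remove it with the help of Theorem~\ref{T:2.3}. The last assertion is the case $P=0$.
\end{proof}

\begin{proof}[Proof of Theorem B]
For $\sigma=\pm1$, Proposition~\ref{P:2.2} gives a finite product $Y_\sigma$ such that $\|(Y_\sigma-U)\psi_k\|<\e/2$ for all $k$. Let $\tau_\sigma$ be the sum of the parameters $t$ in its factors $e^{i\sigma tS_P}$, and put $C=1+2\max\{\tau_1,\tau_{-1}\}$. This number does not depend on $w$, $V_a$, $m_a$, or $Q$.

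Let $T>C/\osc w$. By \eqref{2.1}, there is $\gamma\in\Lambda$ with $|\gamma|>C/(2T)$. Let $\sigma$ be its sign, so that $\tau_\sigma/|\gamma|<T$. By Theorems~\ref{T:2.3} and~\ref{T:2.4} and by \eqref{1.1}, we have $(T',Y_\sigma)\in\cA$ for every $T'\ge\tau_\sigma/|\gamma|$. Take $T'<T$ close to $T$. We find a time $T''<T$, as close to $T$ as we wish, and a control $u$ with
$$
\|(\cR_{T''}(u)-Y_\sigma)\psi_k\|<\e/4,\qquad k=1,\ldots,n.
$$
We may assume that $\|(e^{-i(T-T'')H}-1)\psi_k\|<\e/4$ for all $k$. The required control equals zero during the time $T-T''$ and then follows $u$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Expand $\Psi_0=\sum_k\psi_k\otimes\mathbf s_k$ and $\Psi_1=\sum_k\phi_k\otimes\mathbf s_k$ in an orthonormal basis $\{\mathbf s_k\}$ of $\mathbb S$. Equality of the spin density matrices means that $\lag\psi_k,\psi_l\rag=\lag\phi_k,\phi_l\rag$ for all $k,l$. Hence $\psi_k\mapsto\phi_k$ defines an isometry of $X_0=\operatorname{span}\{\psi_k\}$ onto $X_1=\operatorname{span}\{\phi_k\}$.

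Both states are fixed by $\fS$. So a permutation transforms the families $\{\psi_k\}$ and $\{\phi_k\}$ by the same matrix, which is determined by its action on $\mathbb S$. Thus $X_0$ and $X_1$ are invariant, and the isometry commutes with $\fS$. The orthogonal complements of $X_0$ and $X_1$ in $X_0+X_1$ carry representations with the same character, and these are unitarily equivalent. The isometry therefore extends to an element $U\in\cG$, equal to the identity on $(X_0+X_1)^\perp$. We have $(U\otimes1)\Psi_0=\Psi_1$, and it remains to apply Theorem B with $\osc w=+\infty$.
\end{proof}

\section{Proof of Propositions~\ref{P:1.2} and~\ref{P:1.3}}\label{S:3}

Put $\nu(\Psi)=\||\cV|^{1/2}\Psi\|$. The inequality in (H$_1$) is invariant under translations. Applying it in one variable at a time, we get, for every $\eta>0$,
\begin{equation}\label{3.1}
\nu(\Psi)^2\le\eta\|\nabla\Psi\|^2+C_\eta\|\Psi\|^2,\qquad\Psi\in H^1(M^N).
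\end{equation}
In particular, the form of $H$ is bounded on $H^1(M^N)$, and it is bounded below by $c\|\nabla\Psi\|^2-C\|\Psi\|^2$ with $c>0$.

\begin{proof}[Proof of Proposition~\ref{P:1.2}]
Let $A_\de=g_\de^*(\de H+\Theta_\de)g_\de$. By Trotter's theorem \cite[Theorem VIII.21]{RS}, it suffices to prove that $A_\de\to A$ in the strong resolvent sense. Fix $f\in\cH$ and $z=\pm i$, and set
$$
\psi_\de=(A_\de-z)^{-1}f,\qquad\Psi_\de=g_\de\psi_\de,\qquad\mu_\de=1+\|\Theta_\de\|_{L^\infty}.
$$

{\it Step 1. The potential is negligible.} We claim that
\begin{equation}\label{3.2}
\de\,\nu(\Psi_\de)\,\nu(g_\de\chi)\to0\quad\text{for any }\chi\in\cD.
\end{equation}
We have $\|\psi_\de\|\le\|f\|$. The real part of the identity $\lag(A_\de-z)\psi_\de,\psi_\de\rag=\lag f,\psi_\de\rag$ gives $\de\|\nabla\Psi_\de\|^2\le C\mu_\de$. Since $\eta$ in \eqref{3.1} is arbitrary,
\begin{equation}\label{3.3}
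\de\mu_\de^{-1}\nu(\Psi_\de)^2\to0.
\end{equation}
In case (a), $\mu_\de=1$, and \eqref{1.3} shows that $\de\|\nabla g_\de\chi\|^2$ is bounded. Then $\de\nu(g_\de\chi)^2\to0$ by \eqref{3.1}, and \eqref{3.2} follows. In case (b), $\de\mu_\de$ is bounded, so \eqref{3.3} gives $\de\nu(\Psi_\de)\to0$. Moreover, $\nu(g_\de\chi)=\nu(\chi)<\infty$. Thus \eqref{3.2} holds again.

{\it Step 2. Convergence of the resolvents.} Testing the equation for $\psi_\de$ against $\chi\in\cD$, we obtain
$$
\lag f,\chi\rag=\lag\psi_\de,\,g_\de^*(\de H_0+\Theta_\de)g_\de\chi-\bar z\chi\rag+\de\int_{M^N}\cV\,\Psi_\de\,\overline{g_\de\chi}\dd x.
$$
By \eqref{1.3} and \eqref{3.2}, $\lag\psi_\de,(A-\bar z)\chi\rag\to\lag f,\chi\rag$. The space $(A-\bar z)\cD$ is dense, so $\psi_\de$ converges weakly to $\psi=(A-z)^{-1}f$. Finally,
$$
\|\psi_\de\|^2=\frac{\operatorname{Im}\lag\psi_\de,f\rag}{\operatorname{Im}z}\to\frac{\operatorname{Im}\lag\psi,f\rag}{\operatorname{Im}z}=\|\psi\|^2,
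$$
and the convergence is strong.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:1.3}]
Let $\Pi_a$ be the orthogonal projection onto $E_a$. Let $h_a$ be the operator in $E_a$ defined by the form of $-\Delta/(2m_a)+V_a$, extended by zero to $E_a^\perp$. We set
$$
B_\la=\la(1-\Pi)-h.
$$
The operator $\widehat{1-\Pi}$ vanishes on $\cE$ and dominates $1-\Gamma(\Pi)$, where $\Gamma(\Pi)$ is the projection onto $\cE$. Choose $c$ so large that the form $\mathfrak q$ of $H-\widehat h+c$ dominates both $\|\cdot\|^2$ and a positive multiple of $\|\cdot\|_{H^1}^2$. On $\cE$, the form $\mathfrak q$ coincides with that of $W_\cE+c$.

It is enough to consider an eigenvector $\phi\in\cE$ of $W_\cE$, with eigenvalue $\mu$. Let $K_\la=H+\widehat B_\la+c$ and $\psi_\la=K_\la^{-1}\phi$. Then
$$
\mathfrak q(\psi_\la,\psi_\la)+\la\|(1-\Gamma(\Pi))\psi_\la\|^2\le\lag\phi,\psi_\la\rag\le\|\phi\|^2.
$$
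As $\cE$ is finite-dimensional, every sequence $\la\to\infty$ has a subsequence along which $\psi_\la$ converges to some $\psi\in\cE$, weakly in $H^1$ and strongly in $L^2$. For $\chi\in\cE$ we have $\mathfrak q(\psi_\la,\chi)=\lag\phi,\chi\rag$, and in the limit $(W_\cE+c)\psi=\phi$. We conclude that
$$
\big\|\big(K_\la^{-1}-(\mu+c)^{-1}\big)\phi\big\|\to0.
$$
Thus the spectral measure of $K_\la$ associated with $\phi$ concentrates at $\mu+c$, and $e^{-itK_\la}\phi\to e^{-it(\mu+c)}\phi$.
\end{proof}

\section{Saturation}\label{S:4}

\begin{proof}[Proof of Proposition~\ref{P:2.1}]
Let $\cP$ be the set of measurable $\theta:M\to\R^s$ such that $e^{it\widehat\theta}\in\cA_0$ for all $t\in\R$. It is a vector space. By dominated convergence, it is closed under convergence almost everywhere. For a frequency $k$, we introduce the vector space
$$
E(k)=\{\alpha\in\R^s:\ \alpha\cos(\lag k,x\rag+\sigma)\in\cP\text{ for all }\sigma\in\R\}.
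$$
Note that $E(-k)=E(k)$. We call $k$ {\it good} if $E(k)=\R^s$.

{\it Step 1. The initial directions.} Let $u\in\R^q$ and $\theta=Z\lag u,Q\rag$. The constant control $u/\de$ gives $\cR_\de(u/\de)=e^{-i(\de H+\widehat\theta)}$. The generators converge to $\widehat\theta$ on the domain of $H$, so these operators converge strongly to $e^{-i\widehat\theta}$. By (H$_2$), $Z\in E(k)$ for $k\in\cK$.

If $\theta\in\cP$ is a trigonometric polynomial, then \eqref{0.4} shows that
\begin{equation}\label{4.1}
e^{-it\widehat{\B(\theta)}}\in\cA_0,\qquad t\ge0.
\end{equation}
For $k\in\cK$, the sum $\B(Z\cos\lag k,x\rag)+\B(Z\sin\lag k,x\rag)$ is a constant vector with positive entries. Hence $\cA_0$ contains all constant phases, and $0$ is good.

{\it Step 2. Addition of frequencies.} We claim that
\begin{equation}\label{4.2}
\alpha\in E(k),\quad\beta\in E(l),\quad\lag k,l\rag\ne0\quad\Longrightarrow\quad\alpha\beta/m\in E(k+l).
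\end{equation}
As in \cite{DN}, this comes from a trigonometric identity. Put $X=\lag k,x\rag+\sigma$ and $Y=\lag l,x\rag$. Then
$$
\B(\alpha\cos X+\beta\cos Y)+\B(-\alpha\sin X+\beta\sin Y)=\mathrm{const}-\lag k,l\rag\frac{\alpha\beta}m\cos(X+Y).
$$
Replacing $\sigma$ by $\sigma+\pi$ changes the sign of the last term. So \eqref{4.2} follows from \eqref{4.1} and Step 1.

{\it Step 3. Separation of the species.} Let $k\in\cK$ and $r=Z/m$. By \eqref{4.2}, $mr^2\in E(2k)$. Applying \eqref{4.2} to the frequencies $-k$ and $2k$, we see that $E(k)$ is stable under multiplication by $r^2$. It therefore contains $Z,Zr^2,\ldots,Zr^{2s-2}$. The numbers $r_a^2$ are distinct and $Z_a\ne0$, so these vectors span $\R^s$. Thus every $k\in\cK$ is good.

{\it Step 4. Conclusion.} By \eqref{4.2}, the sum of two non-orthogonal good frequencies is good. In particular, integer multiples of a good frequency are good. Let $v=\sum_in_ik_i$ with $k_i\in\cK$ and non-zero integers $n_i$. For large $n$, none of the vectors $nk_*+\sum_{i\le j}n_ik_i$ is orthogonal to an element of $\cK$. Adding the terms $n_ik_i$ to $nk_*$ one by one, and then adding $-nk_*$, we find that $v$ is good.

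So $\cP$ contains all trigonometric polynomials with frequencies in the group generated by $\cK$. By (H$_2$) and closedness, it contains all trigonometric polynomials on $M$. By the Stone--Weierstrass theorem on compact sets, it contains all continuous functions, and hence all measurable ones.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:2.2}]
Let $G\subset\cG$ be the closure of the set of products, and let $\fg=\fg(G)$. The operator $S_P$ has finite spectrum. Hence $e^{it_nS_P}\to1$ in norm along some sequence $t_n\to+\infty$, and $e^{itS_P}\in G$ for all real $t$. Thus $S_P\in\fg$. Also, $S_1(X)=\widehat X\in\fg$ for all $X\in\fM$.

{\it Step 1. Compressions.} Let $\iota\in\fM$ satisfy $\iota^*\iota=1$. We claim that
\begin{equation}\label{4.3}
B\in\fg\quad\Longrightarrow\quad\Gamma(\iota)^*B\,\Gamma(\iota)\in\fg.
\end{equation}
Indeed, choose unitaries $U_n\in\fM$ whose components agree with those of $\iota$ on the first $n$ vectors of a basis. Then $\Gamma(U_n)\to\Gamma(\iota)$ strongly. The operators $\Gamma(U_n)^*B\,\Gamma(U_n)$ belong to $\fg$ and converge weakly to $\Gamma(\iota)^*B\,\Gamma(\iota)$, so Proposition~\ref{P:1.1} applies.

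Since $L^2(M)$ is infinite-dimensional, we can fix $\iota,\jmath\in\fM$ with
$$
\iota^*\iota=\jmath^*\jmath=1,\qquad\iota^*\jmath=0.
$$

{\it Step 2. Two-body operators.} Let $A\in\fM$ with $0\le A\le1$. We use the classical dilation of $A$ to a projection. The element $R=\iota A^{1/2}+\jmath(1-A)^{1/2}$ satisfies $R^*R=1$. So $P=RR^*$ is an orthogonal projection, and $\iota^*P\iota=A$. By \eqref{4.3},
$$
S_2(ZA,ZA)=\Gamma(\iota)^*S_P\,\Gamma(\iota)\in\fg.
$$
Take $A=\frac12+tX$, with $X$ self-adjoint and $t$ small. The coefficient of $t^2$ shows that $S_2(ZX,ZX)\in\fg$. As $Z$ is invertible, polarisation gives $S_2(X_1,X_2)\in\fg$ for all $X_1,X_2\in\fM$.

{\it Step 3. Induction on the number of bodies.} Let $2\le k<N$, and assume that all values of $S_k$ lie in $\fg$. For $X\in\fM$, put $\tilde X=\iota X\iota^*$ and
$$
B_1=S_k(\iota X\jmath^*,\tilde X,\ldots,\tilde X),\qquad B_2=S_2(\jmath\iota^*,\tilde X).
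$$
Both operators belong to $\fg$. Denote by $\Gamma_j$ the tensor product obtained from $\Gamma(\iota)$ by replacing $\iota$ with $\jmath$ in the $j$-th factor. The relations between $\iota$ and $\jmath$ give
\begin{gather*}
B_1\Gamma(\iota)=0,\qquad B_2\Gamma(\iota)=\sum_j\sum_{l\ne j}\Gamma_jX^{(l)},\\
\Gamma(\iota)^*B_1\Gamma_j=\sum_{\substack{j_1,\ldots,j_k\text{ distinct}\\ j_1=j}}X^{(j_1)}\cdots X^{(j_k)}.
\end{gather*}
In the last identity, the terms with $j_1\ne j$ vanish because $\jmath^*\iota=0$. It follows that
\begin{align*}
\Gamma(\iota)^*[B_1,B_2]\Gamma(\iota)&=\sum_{j_1,\ldots,j_k\text{ distinct}}\ \sum_{l\ne j_1}X^{(j_1)}\cdots X^{(j_k)}X^{(l)}\\
&=S_{k+1}(X,\ldots,X)+(k-1)\,S_k(X^2,X,\ldots,X).
\end{align*}
The left-hand side lies in $\fg$ by \eqref{4.3}, and so does the last term by assumption. Hence $S_{k+1}(X,\ldots,X)\in\fg$. By polarisation, all values of $S_{k+1}$ lie in $\fg$.

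{\it Step 4. Conclusion.} Let $C_1,\ldots,C_N$ be bounded operators in $L^2(M)$. Let $X_j\in\fM$ have the component $C_j$ at the species $a_j$, and zero elsewhere. Then $S_N(X_1,\ldots,X_N)$ is the sum of the conjugates of $C_1\otimes\cdots\otimes C_N$ by the elements of $\fS$. By Step 3, this sum belongs to $\fg$.

Now let $B$ be a bounded operator commuting with $\fS$, and let $\Pi_n$ be finite-rank projections in $L^2(M)$ increasing to the identity. The operator $\Pi_n^{\otimes N}B\,\Pi_n^{\otimes N}$ is a finite sum of elementary tensors and equals its own average over $\fS$. So it lies in $\fg$, and $B\in\fg$ by Proposition~\ref{P:1.1}. By the spectral theorem, any $U\in\cG$ equals $e^{-iB}$ for a bounded self-adjoint $B$ commuting with $\fS$. Therefore $G=\cG$.
\end{proof}

\section{Minimal time}\label{S:5}

\begin{proof}[Proof of Theorem C]
{\it Step 1. Comparison with independent particles.} Let $c$ be the midpoint of the essential infimum and supremum of $w$. If we replace $w$ by $c$ in \eqref{0.2}, the Hamiltonian in \eqref{0.1} becomes a sum of one-particle operators and a constant. Its propagator is a one-body unitary $\Gamma(U')$. The two Hamiltonians differ by a bounded function of modulus at most $\frac12\zeta\osc w$. Duhamel's formula gives
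\begin{equation}\label{5.1}
\|\cR_T(u)-\Gamma(U')\|_{\cH\to\cH}\le\tfrac12\zeta T\osc w.
\end{equation}

{\it Step 2. An entangled target.} Let $f,g\in L^2(M)$ be orthonormal, and put
$$
\psi=f^{\otimes N},\qquad\phi=\frac{f^{\otimes N}+g^{\otimes N}}{\sqrt2}.
$$
Both vectors are fixed by $\fS$, so $\phi=U\psi$ for some $U\in\cG$. The vector $\Gamma(U')\psi$ is a product $\chi_1\otimes\cdots\otimes\chi_N$ of unit vectors. By the Cauchy--Schwarz and Bessel inequalities,
$$
|\lag\Gamma(U')\psi,\phi\rag|\le\frac{|\lag\chi_1,f\rag||\lag\chi_2,f\rag|+|\lag\chi_1,g\rag||\lag\chi_2,g\rag|}{\sqrt2}\le\frac1{\sqrt2}.
$$
Hence $\|\Gamma(U')\psi-\phi\|\ge(2-\sqrt2)^{1/2}>3/4$. If $\|\cR_T(u)\psi-\phi\|<1/4$, then \eqref{5.1} implies that $\zeta T\osc w>1$.
\end{proof}

The same obstruction is present for one species of spinless fermions. One-body unitaries map Slater determinants to Slater determinants, whose one-particle density matrices are projections. For the normalised sum of two determinants built on $2N$ orthonormal orbitals, this matrix is one half of a projection. Such a state therefore lies at a positive distance from all determinants. By \eqref{5.1}, approaching it from a determinant takes a time at least of order $1/\osc w$.

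\end{document}
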